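\documentclass[12pt,twoside]{amsart}

\usepackage{fullpage}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\numberwithin{equation}{section}

\def \R{\mathbb R}
\def \E{\mathbb E}
\def \Tr{\mathcal T}
\def \Ha{\mathcal H}
\def \Lo{\mathcal L}
\def \Di{\mathcal D}
\def \Co{\mathcal C}
\def \one{\mathbf 1}
\def \eps{\varepsilon}
\def \bw{\bar w}
\def \div{\mathrm{div}\,}

\begin{document}

\title[Degenerate convection-diffusion on arbitrary admissible meshes]
{Analysis of the finite volume scheme for degenerate
convection-diffusion on arbitrary admissible meshes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the standard finite volume scheme (monotone flux for the
convection, two-point flux for the diffusion) for the equation
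$\partial_t u+\div F(x,u)=\Delta A(u)$ in $\R^d$, where $A$ is only
Lipschitz continuous and nondecreasing. For $BV$ data, we prove that the
scheme has the optimal order $1/2$ in $L^\infty([0,T],L^1(\R^d))$ on
unstructured meshes. The diffusive part of the estimate requires no
regularity of the mesh: it holds on admissible meshes, Voronoi meshes for
instance, with a constant that depends on $d$ only. The convective part
involves only the aspect ratio of the cells. The proof compares the
numerical solution with a random translate of a smooth solution. Its core
is a one-sided consistency inequality for the two-point Laplacian, uniform
with respect to both the mesh and the discrete unknowns.
\\

\noindent
{\sc R\'esum\'e.}
Nous \'etudions le sch\'ema de volumes finis usuel (flux monotone pour la
convection, flux \`a deux points pour la diffusion) pour l'\'equation
$\partial_t u+\div F(x,u)=\Delta A(u)$ dans $\R^d$, o\`u $A$ est seulement
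lipschitzienne et croissante au sens large. Pour une donn\'ee $BV$, nous
\'etablissons l'ordre optimal $1/2$ dans $L^\infty([0,T],L^1(\R^d))$ sur
des maillages non structur\'es. La partie diffusive de l'estimation ne
demande aucune r\'egularit\'e du maillage admissible, et la partie
convective ne fait intervenir que l'aplatissement des mailles. La preuve
repose sur une in\'egalit\'e de consistance unilat\'erale pour le
laplacien \`a deux points, uniforme par rapport au maillage et aux
inconnues discr\`etes.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the finite volume approximation, on
unstructured meshes and in any dimension $d\geq1$, of the problem
\begin{equation}\label{pb}
\left\{\begin{array}{l}
\partial_t u+\div F(x,u)=\Delta A(u),\quad (t,x)\in(0,\infty)\times\R^d,\\
u(0,x)=u^0(x),\quad x\in\R^d.
\end{array}\right.
\end{equation}
The velocity $\partial_uF$ is bounded, and it is Lipschitz continuous and
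divergence-free in $x$. The datum $u^0$ belongs to
$L^1\cap L^\infty\cap BV$. The function $A$ is Lipschitz continuous and
nondecreasing, and it may be constant on intervals. Thus \eqref{pb} covers
transport, scalar conservation laws, the porous medium equation, the
Stefan problem, and mixed models of two-phase flow or sedimentation.
Solutions may be discontinuous, and $u$ always denotes the entropy
solution.

The usual scheme for \eqref{pb} combines an upwind, or more generally
monotone, convective flux with a two-point diffusive flux (see
\cite{EGH,EGHM} and Section \ref{frame}). It is set on an
\emph{admissible} mesh: the segment joining the centers of two adjacent
cells is orthogonal to their common face.

For linear transport, Delarue and Lagouti\`ere \cite{DL} related the error
of this scheme to the fluctuations of a Markov chain, and so explained why
its order in the mesh size $h$ is $1/2$ on unstructured meshes. Three
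obstacles prevent a direct extension to \eqref{pb}. The total variation of
the numerical solution need not be bounded \cite{Des}. The two-point
Laplacian is not translation invariant, and its truncation error does not
tend to zero with $h$. Lastly, the stability of \eqref{pb} rests on an
exact balance between two parabolic dissipations and a cross term
\cite{Car}, and this balance is broken by the lack of a discrete chain
rule.

Let us outline how we deal with them. We compare the numerical solution
with $v(t,\cdot-Y)$, where $Y$ is a random vector of size $\eps\geq h$ and
$v$ is a smooth solution of a slightly modified equation. Put $w=A(v)$.
After averaging in $Y$, the cross term is linear in $\nabla w$, and any
part of it can be discarded at a cost equal to $1/\eps$ times the $L^1$
norm of that part of $\nabla w$, \emph{whatever the numerical solution
is}. We discard a fraction of order $h|\nabla^2w|/|\nabla w|$. The same
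fraction of the dissipations is then left unused, and it is enough to
absorb the inconsistency of the scheme. The total cost is
$(h/\eps)\|\nabla^2w\|_{L^1}$, with a constant that does not depend on the
mesh. (See Theorem \ref{th:diff}.) It remains to show that $\nabla^2w$ is
integrable in time and space, uniformly in the degeneracy, and to absorb
the convective error by a small artificial viscosity put in the equation
for $v$.

Let $M$ and $\lambda$ be the Lipschitz constants of $A$ and of the
numerical flux, let $\kappa$ be that of the velocity, and let $\beta$ be
the largest aspect ratio of the cells. We obtain
\begin{equation}\label{main}
\|u_h(t)-u(t)\|_{L^1(\R^d)}\leq Ce^{C\beta\kappa t}\,|u^0|_{BV}
\Bigl(h+(\beta\lambda ht)^{1/2}+h^{1/2}(Mt)^{1/4}\Bigr),
\end{equation}
where $C$ depends on $d$ only. This holds for the semi-discrete scheme
(see Theorem \ref{th:semi}) and for the explicit scheme under the usual
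stability condition. The implicit scheme is treated as well. (See Theorem
\ref{th:full}.) The exponent $1/2$ is optimal. No lower bound on $A'$, no
quasi-uniformity of the mesh and no compatibility condition on $u^0$ is
needed. Without convection, the shape of the cells disappears from the
estimate altogether. (See Corollary \ref{cor:pure}.)

We now recall the earlier results.

For $A=0$, the order $1/2$ on Cartesian grids is due to Kuznetsov
\cite{Kuz}, and it is sharp \cite{TT,Sab}. On unstructured meshes, the
order $1/4$ was obtained by Cockburn, Coquel and LeFloch \cite{CCL}, Vila
\cite{Vil} and Chainais-Hillairet \cite{Cha}; see also
\cite[Section 30]{EGH}. For a linear flux, it was raised to $1/2$ by
Merlet and Vovelle \cite{MV} and then, by the probabilistic method, in
\cite{DL}.

For $F=0$, duality methods give error bounds for finite elements in energy
norms, see for instance Nochetto and Verdi \cite{NV}.

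For the full problem, convergence without an order was proved by Evje and
Karlsen \cite{EK} for difference schemes, and by Eymard, Gallou\"et,
Herbin and Michel \cite{EGHM} and Andreianov, Bendahmane and Karlsen
\cite{ABK} for finite volume schemes. Ohlberger \cite{Ohl} gave
\emph{a posteriori} bounds. The published \emph{a priori} estimates that we
know of all concern uniform Cartesian grids:
\begin{itemize}
\item in dimension one, Karlsen, Koley and Risebro \cite{KKR} prove the
order $1/11$, and Karlsen, Risebro and Storr\o sten \cite{KRS1} prove the
order $1/3$ when $\partial_xA(u^0)\in BV$;
\item in dimension $d$, the latter authors \cite{KRS2} prove the order
$2/(19+d)$.
\end{itemize}
In \cite{KRS1}, error bounds for \eqref{pb} that remain valid as the
diffusion vanishes are described as a long-standing open problem.
Estimate \eqref{main} is such a bound, with the optimal order, on
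unstructured meshes.

Several of our tools are borrowed. The random translation is the doubling
of variables of Kruzhkov and Kuznetsov, in its second order form
\cite{Car,CGri}. The aim of using the regularity of the continuous
solution only is that of Cockburn and Gremaud \cite{CGre}. The bound on
$\partial_tv$ adapts the scaling argument of B\'enilan and Crandall
\cite{BC}, and the splitting of the Hessian along level sets is familiar
from \cite{SZ}. The time discretization is handled by classical semigroup
arguments \cite{CL,MO,Bre}.

Section \ref{frame} describes the scheme. Section \ref{principle} sets up
the comparison with the random translate. Section \ref{diff}, which
contains the main argument, deals with the diffusive term. In Section
\ref{general} we treat the convective term and prove the error estimates.
Two auxiliary results are proved in the Annex, Section \ref{annex}.

\section{Framework and notations}\label{frame}

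The functions $A:\R\to\R$ and $F:\R^d\times\R\to\R^d$ are continuous. We
put $a(x,s)=\partial_sF(x,s)$ and assume, derivatives being taken in the
sense of distributions, that
\begin{equation}\label{hyp}
A(0)=0,\quad 0\leq A'\leq M,\quad F(x,0)=0,\quad {\rm div}_xF=0,\quad
|a|\leq\lambda,\quad|\nabla_xa|\leq\kappa.
\end{equation}
Problem \eqref{pb} then has a unique entropy solution $u$. We only use the
following classical property of $u$ \cite{VH,Car,KR}: if $F$, $A$ and
$u^0$ are regularized and a vanishing viscosity is added, then the
classical solutions converge to $u(t)$ in $L^1_{\rm loc}$ for every $t$.

The mesh $\Tr$ is a locally finite family of compact convex polytopes,
with nonempty disjoint interiors, that covers $\R^d$. We write $h_K$ for
the diameter of $K$, $|K|$ for its volume, and
$h=\sup_Kh_K<\infty$. We denote by $\Ha$ the $(d-1)$-dimensional Hausdorff
measure. We write $K\sim L$ when $K\neq L$ and the \emph{face}
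$\sigma=K\cap L$ has positive measure $|\sigma|=\Ha(\sigma)$. The unit
normal to $\sigma$ pointing from $K$ to $L$ is $n_{K,L}$. The mesh is
assumed to be \emph{admissible}: there are points $x_K\in K$ such that
\begin{equation}\label{orth}
x_L-x_K=d_\sigma\,n_{K,L}\quad\text{with }d_\sigma>0,\qquad K\sim L.
\end{equation}
Voronoi meshes have this property. Let $r_{K,L}\in[0,h]$ be the distance
from $x_K$ to the hyperplane of $\sigma$, so that
$d_\sigma=r_{K,L}+r_{L,K}$. By Green's formula,
\begin{equation}\label{green}
\sum_{L\sim K}|\sigma|\,n_{K,L}=0,\qquad
\sum_{L\sim K}|\sigma|\,r_{K,L}=d\,|K|.
\end{equation}
We set
\[
\tau_\sigma=\frac{|\sigma|}{d_\sigma},\qquad
\beta=\sup_{K}\frac{h_K}{|K|}\sum_{L\sim K}|\sigma|\geq1 .
\]
As the mesh is infinite, we assume that
$\sup_K|K|^{-1}\sum_{L\sim K}\tau_\sigma<\infty$. This makes $\beta$
finite and justifies the rearrangements of series below. The value of this
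supremum never enters the estimates.

The numerical flux $g_{K,L}(s,s')$ is nondecreasing in $s$, nonincreasing
in $s'$, $\lambda$-Lipschitz continuous in each variable, and satisfies
\begin{equation}\label{flux}
g_{K,L}(s,s')=-g_{L,K}(s',s),\qquad
g_{K,L}(s,s)=F_{K,L}(s):=\frac1{|\sigma|}\int_\sigma F(x,s)\cdot n_{K,L}\,d\Ha(x).
\end{equation}
The upwind, Godunov, Engquist--Osher and Lax--Friedrichs fluxes are
examples. Let $L^1_\Tr$ be the space of integrable functions that are
constant on each cell. For $U\in L^1_\Tr$, put
\[
B(U)_K=\frac1{|K|}\sum_{L\sim K}\Bigl(\tau_\sigma\bigl(A(U_L)-A(U_K)\bigr)
-|\sigma|\,g_{K,L}(U_K,U_L)\Bigr).
\]
The map $B$ is Lipschitz continuous on $L^1_\Tr$. Starting from the cell
averages $u_h^0$ of $u^0$, we consider the semi-discrete, explicit and
implicit schemes
\begin{equation}\label{schemes}
\frac{du_h}{dt}=B(u_h),\qquad
u_h^{n+1}=u_h^n+\Delta t\,B(u_h^n),\qquad
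u_h^{n+1}=u_h^n+\Delta t\,B(u_h^{n+1}).
\end{equation}
The value of $u_h$ in $K$ is written $u_K$. The explicit scheme is used
under the Courant--Friedrichs--Lewy condition
\begin{equation}\label{CFL}
\frac{\Delta t}{|K|}\sum_{L\sim K}\bigl(\lambda|\sigma|+M\tau_\sigma\bigr)\leq1,
\qquad K\in\Tr.
\end{equation}

Throughout, $\|\cdot\|$ is the norm of $L^1(\R^d)$, and $C,c$ are positive
constants that depend on $d$ only. A sum over $\sigma$ counts each face
once. We also set
\[
R(t)=\beta\lambda t+(Mt)^{1/2},\qquad V=e^{C\beta\kappa T}|u^0|_{BV},
\]
where $T>0$ is a fixed time. The constant in $V$ may increase from one
occurrence to the next, so that $(1+\beta\kappa T)V$ may be replaced by
$V$.

\section{Principle of the Analysis}\label{principle}

Until Theorem \ref{th:semi}, the data are \emph{smooth}: $a$ and $A'$ are
$\mathcal C^\infty$ with bounded derivatives, $\inf A'>0$, and
$u^0\in\mathcal C^\infty_c(\R^d)$. No estimate depends on these
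assumptions in a quantitative way.

\subsection{An Auxiliary Solution}

Let $\Lambda_1,\Lambda_2\geq1$ be two constants depending on $d$ only, to
be chosen in Subsection \ref{conv}. Put
\[
\ell=\Lambda_1h,\qquad \omega=\Lambda_2\beta\lambda/\ell,\qquad
\Lo v=\omega\,(J*v-v),
\]
where $J$ is the uniform probability density on the ball $B(0,2\ell)$. Let
$v$ solve
\begin{equation}\label{eqv}
\partial_tv+\div F(x,v)=\Delta A(v)+\Lo v,\qquad v(0)=u^0.
\end{equation}
This equation is uniformly parabolic and $\Lo$ is a bounded operator.
Hence $v$ is smooth, and $v$ and its derivatives are bounded and
integrable in $x$, locally uniformly in $t$. The following bounds are
proved in the Annex.

\begin{prop}\label{prop:reg}
For $0<t\leq T$,
\[
\|\nabla v(t)\|\leq V,\qquad \|\partial_tv(t)\|\leq CV\frac{R(t)}t,\qquad
\int_0^T\|\nabla^2A(v(t))\|\,dt\leq CVR(T).
\]
The same bounds hold for $u$.
\end{prop}

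\subsection{Random Translations}

Fix $\eps\geq\ell$. Let $\rho_0$ be the probability density proportional
to $\exp(-(1+|y|^2/\eps^2)^{1/2})$. Let $\varphi$ be an even smooth
probability density supported in $B(0,\ell)$, obtained from a fixed one by
scaling. The density $\rho=\rho_0*\varphi$ satisfies
\begin{equation}\label{rho}
|\nabla\rho|\leq\rho/\eps,\qquad|\nabla^2\rho|\leq C\rho/\eps^2,\qquad
\int|y|\rho(y)\,dy\leq C\eps,\qquad \rho_0\leq C\rho,
\end{equation}
with constants independent of $\Lambda_1$. In particular
$\rho(y)\leq C\rho(y')$ whenever $|y-y'|\leq100\eps$. We use this
repeatedly without further mention. It implies that
$\sum_K|K|\rho(x_K-z)\leq C$ for every $z$.

Let $Y$ be a random vector with density $\rho$. For the semi-discrete
scheme, we study
\[
E(t)=\sum_K|K|\;\E\bigl[\bigl(u_K(t)-v(t,x_K-Y)\bigr)_+\bigr].
\]
At a given time, we write
\[
w=A(v),\qquad W_K=A(u_K),\qquad
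\chi_K(z)=\one_{\{v(z)<u_K\}}=\one_{\{w(z)<W_K\}},
\]
and we introduce the diffusive and convective terms
\begin{align}
\Di&=\sum_K(\rho*\chi_K)(x_K)\sum_{L\sim K}\tau_\sigma(W_L-W_K)
-\sum_K\int_K\rho*(\chi_K\Delta w)\,dx,\label{defD}\\
\Co&=-\sum_K(\rho*\chi_K)(x_K)\sum_{L\sim K}|\sigma|g_{K,L}(u_K,u_L)
+\sum_K\int_K\rho*\bigl(\chi_K(\div F(\cdot,v)-\Lo v)\bigr)dx.\label{defC}
\end{align}

\begin{prop}\label{prop:E}
For almost every $t$, $E'\leq\Di+\Co+C(h/\eps)\|\partial_tv\|$.
\end{prop}
\noindent{\bf Proof.}
The function $E$ is locally Lipschitz continuous, and
\[
E'=\sum_K|K|\bigl[(\rho*\chi_K)(x_K)\,u_K'-\rho*(\chi_K\partial_tv)(x_K)\bigr].
\]
For $x\in K$, we have $|\rho(x_K-z)-\rho(x-z)|\leq C(h/\eps)\rho(x-z)$. We
may thus replace the second term by its mean over $K$, with a total error
of at most $C(h/\eps)\|\partial_tv\|$. We then use \eqref{schemes} and
\eqref{eqv}. \qed

\subsection{A First Example: $w$ Affine}

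For any real numbers $f_K,f_L$, the monotonicity of $s\mapsto\one_{\{s>0\}}$
gives
\begin{equation}\label{kato}
\bigl(\one_{\{f_L<W_L\}}-\one_{\{f_K<W_K\}}\bigr)(W_L-W_K)\geq
\bigl(\one_{\{f_L<W_L\}}-\one_{\{f_K<W_K\}}\bigr)(f_L-f_K).
\end{equation}
The rest of this subsection is only a guide. Summing by parts and using
\eqref{kato} with $f_K=w(x_K-Y)$, we can bound $\Di$ by the expectation of
\[
\sum_K\chi_K(x_K-Y)\sum_{L\sim K}\tau_\sigma\bigl(w(x_L-Y)-w(x_K-Y)\bigr)
-\sum_K\int_K(\chi_K\Delta w)(x-Y)\,dx.
\]
If $w$ is affine, every term vanishes by \eqref{orth} and \eqref{green}.
For a general $w$, the terms are of the size of $\nabla^2w$ and contain no
small factor. Indeed the scheme is not consistent, and $\chi_K$ may
oscillate from cell to cell. The next section gains a factor $h/\eps$ by
keeping part of what has been lost in \eqref{kato}.

\section{Analysis of the Diffusive Term}\label{diff}

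This section is independent of the equation. Here $(W_K)$ is \emph{any}
element of $L^1_\Tr$, and $w$ is \emph{any} smooth function such that $w$,
$\nabla w$ and $\nabla^2w$ are bounded and integrable. We put
$\chi_K=\one_{\{w<W_K\}}$ and define $\Di$ by \eqref{defD}. Of $\rho$, we
only use \eqref{rho} and $\eps\geq h$. The quantity $\beta$ plays no role.

\subsection{Dissipations and Cross Term}

We label each face $\sigma=K\cap L$ so that $W_K\leq W_L$, and we put
$n=n_{K,L}$ and $I_\sigma=[W_K,W_L)$. Let $f$ be a function with the same
regularity as $w$, let $\Sigma_s(f)=\{f=s,\ \nabla f\neq0\}$, and let
$\gamma:\R^d\to[0,1]$ be a weight. With $dl$ the length element, we set
\begin{align*}
X^1_\sigma[f,\gamma]&=\tau_\sigma\int_{[x_K,x_L]}
\rho*\bigl(\gamma\one_{\{f\in I_\sigma\}}\partial_nf\bigr)\,dl,
\qquad
X^2_\sigma[f,\gamma]=\int_\sigma
\rho*\bigl(\gamma\one_{\{f\in I_\sigma\}}\partial_nf\bigr)\,d\Ha,\\
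D_\sigma[f,\gamma]&=\tau_\sigma\int_{\{f\in I_\sigma\}}\gamma
\bigl[\rho(x_L-z)(f-W_K)+\rho(x_K-z)(W_L-f)\bigr]dz,\\
D_K[f,\gamma]&=\int_K\int_{\Sigma_{W_K}(f)}\rho(x-z)\,\gamma\,|\nabla f|\,d\Ha(z)\,dx.
\end{align*}
The \emph{cross term} and the \emph{dissipation} are
\[
X[f,\gamma]=\sum_\sigma(X^1_\sigma+X^2_\sigma)[f,\gamma],\qquad
D[f,\gamma]=\sum_\sigma D_\sigma[f,\gamma]+\sum_KD_K[f,\gamma]\geq0.
\]
Both are linear in $\gamma$.

We need two identities. The function $\phi(s)=(W_L-s)_+-(W_K-s)_+$ has
derivative $-\one_{I_\sigma}$ and satisfies
\begin{align*}
(W_L-W_K)\one_{\{s<W_L\}}&=\phi(s)+\one_{I_\sigma}(s)(s-W_K),\\
(W_L-W_K)\one_{\{s<W_K\}}&=\phi(s)-\one_{I_\sigma}(s)(W_L-s).
\end{align*}
Hence, for $y\in\R^d$, $f_K=f(x_K-y)$ and $f_L=f(x_L-y)$,
\begin{equation}\label{id1}
\begin{split}
(W_L-W_K)\bigl(\one_{\{f_L<W_L\}}-\one_{\{f_K<W_K\}}\bigr)
&=\one_{I_\sigma}(f_L)(f_L-W_K)+\one_{I_\sigma}(f_K)(W_L-f_K)\\
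&\quad-\int_{[x_K,x_L]}\bigl(\one_{\{f\in I_\sigma\}}\partial_nf\bigr)(x-y)\,dl(x).
\end{split}
\end{equation}
Next, if $\gamma$ is Lipschitz continuous and $\nabla f\neq0$ on its
support, then
\begin{equation}\label{level}
\one_{\{f<s\}}\div(\gamma\nabla f)-\div\bigl(\one_{\{f<s\}}\gamma\nabla f\bigr)
=\gamma|\nabla f|\,\Ha\lfloor\Sigma_s(f).
\end{equation}
We take $s=W_K$, convolve with $\rho$, integrate over $K$ and sum over
$K$. By Green's formula,
\begin{equation}\label{id2}
-\sum_K\int_K\rho*\bigl(\one_{\{f<W_K\}}\div(\gamma\nabla f)\bigr)dx
=\sum_\sigma X^2_\sigma[f,\gamma]-\sum_KD_K[f,\gamma].
\end{equation}

\begin{lem}\label{lem:split}
We have $\Di\leq X[w,1]-D[w,1]$. In particular $D[w,1]$ is finite.
\end{lem}
\noindent{\bf Proof.}
Summing by parts and integrating \eqref{id1} against $\rho(y)dy$, we see
that the first sum in \eqref{defD} equals
$\sum_\sigma(X^1_\sigma-D_\sigma)[w,1]$. For $f=w$ and $\gamma=1$, the
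left-hand side of \eqref{level} is $\one_{\{w<s\}}\Delta w+\Delta(s-w)_+$.
By Kato's inequality this is a nonnegative measure, and it coincides with
the right-hand side on the open set $\{\nabla w\neq0\}$. So \eqref{id2}
holds with ``$\leq$'' in this case. \qed
\vspace{5pt}

The next lemma says that the cross term is cheap, however much $(W_K)$
oscillates.

\begin{lem}\label{lem:cross}
For two functions $f,\tilde f$ as above and any weight $\gamma$,
\[
|X[f,\gamma]|\leq\frac C\eps\|\gamma\nabla f\|,\qquad
\bigl|X[f,1]-X[\tilde f,1]\bigr|\leq\frac C{\eps^2}\|f-\tilde f\|.
\]
\end{lem}
\noindent{\bf Proof.}
We write $\one_{\{f\in I_\sigma\}}=\one_{\{f<W_L\}}-\one_{\{f<W_K\}}$ and
collect the terms cell by cell. Using the first identity in \eqref{green},
we get $X[f,\gamma]=-\sum_K\int\one_{\{f<W_K\}}\gamma\nabla f\cdot\Gamma_K\,dz$,
where
\[
\Gamma_K(z)=\sum_{L\sim K}\tau_\sigma n_{K,L}\int_{[x_K,x_L]}
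\bigl(\rho(x-z)-\rho(x_K-z)\bigr)dl(x)+\int_K\nabla\rho(x-z)\,dx.
\]
By \eqref{rho},
\[
\eps|\Gamma_K(z)|+\eps^2|\div\Gamma_K(z)|\leq
C\Bigl(|K|+\sum_{L\sim K}|\sigma|d_\sigma\Bigr)\rho(x_K-z).
\]
Since $d_\sigma=r_{K,L}+r_{L,K}$ and $\rho(x_K-z)\leq C\rho(x_L-z)$, the
second identity in \eqref{green} shows that the sum over $K$ of the
right-hand side is at most $C$. This gives the first bound. For the
second one, $\one_{\{f<s\}}\nabla f=-\nabla(s-f)_+$ yields
$X[f,1]=-\sum_K\int(W_K-f)_+\,\div\Gamma_K\,dz$. \qed

\subsection{The Weights}

If $w=0$, Lemma \ref{lem:split} gives $\Di\leq0$, so we assume $w\neq0$.
Let $\eta$ be an even smooth probability density supported in $B(0,h)$,
obtained from a fixed one by scaling. Let $\Lambda\geq100$ be a large
constant depending on $d$ only. \emph{Until the proof of Theorem
\ref{th:diff}, the constants $C$ and $c$ do not depend on $\Lambda$.} We
set
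\[
\bw=\eta*w,\qquad
\Omega(z)=h^{1-d}\int e^{-|z-z'|/(\Lambda h)}|\nabla^2w(z')|\,dz',\qquad
\theta=\frac{\Omega}{|\nabla\bw|}\in(0,\infty],
\]
and we define two weights,
\[
\gamma_1=(1-\Lambda\theta)_+,\qquad\gamma_2=(1-2\Lambda\theta)_+.
\]
Thus $\theta$ measures how far $w$ is from an affine function at the scale
$h$. Clearly,
\begin{equation}\label{Omega}
\|\Omega\|\leq C\Lambda^dh\|\nabla^2w\|,\qquad
|\nabla\Omega|\leq\frac{\Omega}{\Lambda h},\qquad
\int_{B(\zeta,100h)}|\nabla^2w|\leq Ch^{d-1}\Omega(\zeta).
\end{equation}
The last bound gives $h|\nabla^2\bw|\leq C\Omega(\zeta)$ on $B(\zeta,50h)$.
Consequently, if $\Lambda$ is large and $\theta(\zeta)\leq1/\Lambda$, then
for all $z\in B(\zeta,50h)$,
\begin{equation}\label{local}
|\nabla\bw(z)-\nabla\bw(\zeta)|\leq C\Omega(\zeta)\leq\tfrac14|\nabla\bw(\zeta)|,
\qquad
\frac{\theta(z)}{\theta(\zeta)},\ \frac{\Omega(z)}{\Omega(\zeta)}
\in\Bigl[\frac34,\frac43\Bigr].
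\end{equation}
Moreover $h|\nabla\theta|\leq\theta(\Lambda^{-1}+C\theta)\leq C\theta/\Lambda$
where $\theta\leq1/\Lambda$. Hence the weights are Lipschitz continuous,
and
\begin{equation}\label{gradgamma}
h|\nabla\gamma_1|\leq C\theta\one_{\{\theta\leq1/\Lambda\}},\qquad
h|\nabla\gamma_2|\leq C\theta\one_S,\qquad
h|\nabla(\gamma_2\nabla\bw)|\leq C\Omega\one_S,
\end{equation}
where $S=\{\theta\leq1/(2\Lambda)\}$. Let $S_j$ be the set of points at
distance at most $jh$ from $S$. By \eqref{local},
\begin{equation}\label{slack}
\Lambda\theta\leq2/3\quad\text{and}\quad
\gamma_1-\gamma_2=\min(\Lambda\theta,1-\Lambda\theta)\geq\Lambda\theta/2
\qquad\text{on }S_6.
\end{equation}

\subsection{Comparison of the Dissipations}

The function $\nabla^2w$ is only controlled in $L^1$, so the level sets of
$w$ may be very different from those of $\bw$. A one-sided comparison
nevertheless holds at every level.

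\begin{lem}\label{lem:comp}
If $\Lambda$ is large enough, then $D[\bw,\gamma_1]\leq D[w,1]$.
\end{lem}
\noindent{\bf Proof.}
We show that, for all $x\in\R^d$, $s\in\R$ and $p\in\{-1,1\}$,
\begin{equation}\label{levelcomp}
\int_{\Sigma_s(\bw)}\rho(x-z)\gamma_1|\nabla\bw|^p\,d\Ha
\leq\int_{\Sigma_s(w)}\rho(x-z)|\nabla w|^p\,d\Ha.
\end{equation}
The case $p=1$ compares the terms $D_K$. By the coarea formula, the case
$p=-1$ compares the terms $D_\sigma$.

Let $(\pi_j)$ be a partition of unity made of the translates of one
function by a cubic lattice of step $ch$, with supports of diameter at
most $h$ and with $|\nabla\pi_j|\leq C/h$. We keep only the indices $j$
for which the support of $\pi_j$ contains a point $\zeta_j$ with
$\bw(\zeta_j)=s$ and $\theta(\zeta_j)<1/\Lambda$. The others do not
contribute to the left-hand side of \eqref{levelcomp}. For such a $j$, put
\[
q=\nabla\bw(\zeta_j),\quad e=q/|q|,\quad\theta_j=\theta(\zeta_j),\quad
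\rho_j=\rho(x-\zeta_j),\quad\psi_j=\rho(x-\cdot)\gamma_1\pi_j.
\]
Then $\psi_j+h|\nabla\psi_j|\leq C\rho_j$, and $\psi_j$ is supported in the
cylinder
\[
Z_j=\{\zeta_j+z'+te:\ z'\perp e,\ |z'|\leq h,\ |t|\leq h\}.
\]
We regard $Z_j$ as a union of segments indexed by $z'$. (If $d=1$, there
is a single segment and $dz'$ is a unit mass.) On each of them we measure
the distance to the affine function by
\[
\Xi(z')=\sum_{f\in\{w,\bw\}}\ \sup_{|t|\leq h}
\Bigl(|\nabla f-q|+h^{-1}\bigl|f-s-|q|t\bigr|\Bigr)(\zeta_j+z'+te).
\]
The term $f=\bw$ is at most $C\theta_j|q|$, by \eqref{local}. To pass from
$\bw$ to $w$, we bound the supremum of a function on a segment by its mean
plus the integral of its derivative. Since $\eta$ is even, \eqref{Omega}
gives
\[
\int_{Z_j}\Bigl(\frac{|w-\bw|}{h^2}+\frac{|\nabla(w-\bw)|}h
+|\nabla^2(w-\bw)|\Bigr)\leq C\int_{B(\zeta_j,3h)}|\nabla^2w|
\leq Ch^{d-1}\theta_j|q|.
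\]
Therefore
\begin{equation}\label{Xi}
\int\Xi(z')\,dz'\leq Ch^{d-1}\theta_j|q|.
\end{equation}

Call a segment \emph{good} if $\Xi(z')\leq|q|/2$. On a good segment,
$\partial_ew\geq|q|/2$ and $w$ takes the value $s$ exactly once, at a
point where $|t|\leq h\Xi(z')/|q|$. For large $\Lambda$, the same is true
of $\bw$ on every segment. By the area formula, the part of the integral
$\int_{\Sigma_s(f)}\psi_j|\nabla f|^pd\Ha$ carried by such segments is the
integral in $z'$ of $\psi_j|\nabla f|^{p+1}/\partial_ef$, evaluated at the
crossing point. On a good segment, the integrands for $w$ and for $\bw$
differ by at most $C\rho_j|q|^{p-1}\Xi(z')$. On any other segment, the
integrand for $\bw$ is at most $C\rho_j|q|^p\leq C\rho_j|q|^{p-1}\Xi(z')$.
By \eqref{Xi},
\[
\int_{\Sigma_s(\bw)}\psi_j|\nabla\bw|^p\,d\Ha\leq
\int_{\Sigma_s(w)}\psi_j|\nabla w|^p\,d\Ha+C\theta_j\rho_j|q|^ph^{d-1}.
\]
Since $\theta_j<1/\Lambda$, \eqref{Xi} and Markov's inequality also show
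that at least half of the segments are good when $\Lambda$ is large. Thus
\[
\rho_j|q|^ph^{d-1}\leq C\int_{\Sigma_s(w)\cap Z_j}\rho(x-z)|\nabla w|^p\,d\Ha.
\]
Summing over $j$, we bound the left-hand side of \eqref{levelcomp} by
\[
\int_{\Sigma_s(w)}\rho(x-z)\Bigl(\gamma_1+C\sum_j\theta_j\one_{Z_j}\Bigr)
|\nabla w|^p\,d\Ha.
\]
The cylinders have bounded overlap, and
$\theta_j\leq2\min(\theta,1/\Lambda)$ on $Z_j$. The parenthesis is
therefore at most $\gamma_1+C\min(\theta,1/\Lambda)$. As
$1-\gamma_1=\Lambda\min(\theta,1/\Lambda)$, it is at most $1$ for
$\Lambda\geq C$. \qed

\subsection{Absorbing the Inconsistency}

We start with a bound on thin neighborhoods of the level sets of $\bw$.
For $0\leq r\leq h$, let
\[
P(s,r)=\{z\in S_2:\ |\bw(z)-s|\leq2r|\nabla\bw(z)|\}.
\]
By \eqref{local}, $P(s,r)$ contains every $z\in S_2$ for which
$\one_{\{\bw<s\}}$ is not constant on the closed ball of center $z$ and
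radius $r$.

\begin{lem}\label{lem:slab}
For all $x\in\R^d$, $s\in\R$ and $0\leq r\leq h$,
\[
\int_{P(s,r)}\rho(x-z)\Omega\,dz\leq
Cr\int_{\Sigma_s(\bw)\cap S_6}\rho(x-z)\Omega\,d\Ha.
\]
\end{lem}
\noindent{\bf Proof.}
Take a maximal $h$-separated family $(\zeta_j)$ in $P(s,r)$. The balls
$B(\zeta_j,h)$ cover $P(s,r)$, and the balls $B(\zeta_j,4h)\subset S_6$
have bounded overlap. Put $q=\nabla\bw(\zeta_j)$. By \eqref{local}, near
$\zeta_j$ the function $\bw$ increases in the direction of $q$ with slope
at least $3|q|/4$. Hence $P(s,r)\cap B(\zeta_j,h)$, on which
$|\bw-s|\leq3r|q|$, has volume at most $Crh^{d-1}$. Moreover every line
parallel to $q$ that meets $B(\zeta_j,h)$ meets $\Sigma_s(\bw)$ inside
$B(\zeta_j,4h)$. So $\Ha(\Sigma_s(\bw)\cap B(\zeta_j,4h))\geq ch^{d-1}$.
Finally, $\rho(x-\cdot)\Omega$ varies by a bounded factor on
$B(\zeta_j,4h)$. \qed

\begin{lem}\label{lem:absorb}
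If $\Lambda$ is large enough, then $X[\bw,\gamma_2]\leq D[\bw,\gamma_1]$.
\end{lem}
\noindent{\bf Proof.}
{\it Step 1: the unused dissipation.} Put
\[
m_K=\int_{\Sigma_{W_K}(\bw)\cap S_6}\rho(x_K-z)\Omega\,d\Ha,\qquad
m_\sigma=\tau_\sigma(W_L-W_K)\int_{S_2\cap\{\bw\in I_\sigma\}}\rho(x_K-z)\theta\,dz,
\]
and $m=\sum_K|K|m_K+\sum_\sigma m_\sigma$. By \eqref{slack},
\begin{equation}\label{unused}
D[\bw,\gamma_1]-D[\bw,\gamma_2]\geq c\Lambda m.
\end{equation}
These quantities are finite by Lemmas \ref{lem:split} and \ref{lem:comp}.
It is thus enough to prove that
\begin{equation}\label{goal}
X[\bw,\gamma_2]-D[\bw,\gamma_2]\leq Cm.
\end{equation}
We shall meet the quantity
\[
N_\sigma=|\sigma|\int_{S_2\cap\{\bw\in I_\sigma\}}\rho(x_K-z)\Omega\,dz.
\]
The points where $d_\sigma|\nabla\bw|\leq W_L-W_K$ contribute at most
$m_\sigma$ to $N_\sigma$, because $\Omega=\theta|\nabla\bw|$. At the other
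points,
\[
(\bw-W_K)+(W_L-\bw)<(r_{K,L}+r_{L,K})|\nabla\bw|,
\]
so they lie in $P(W_K,r_{K,L})\cup P(W_L,r_{L,K})$. By Lemma
\ref{lem:slab},
\begin{equation}\label{Nsigma}
N_\sigma\leq m_\sigma+C|\sigma|(r_{K,L}m_K+r_{L,K}m_L).
\end{equation}
By \eqref{green}, the sum over $\sigma$ of the right-hand side is at most
$Cm$, whatever the shape of the cells.

In the remaining steps, $\gamma$ stands for $\gamma_2$, the argument
$[\bw,\gamma_2]$ is omitted, and
\[
\iota_K(y)=\one_{\{\bw(x_K-y)<W_K\}}.
\]
The convex hull of two adjacent cells has diameter at most $2h$. If its
translate by $-y$ meets $S$, then this translate is contained in $S_2$,
and $\theta$ and $\Omega$ vary on it by a bounded factor. Otherwise
$\gamma$ vanishes on it.

{\it Step 2: the face terms.} We multiply \eqref{id1}, written for $\bw$,
by $\tau_\sigma\rho(y)\gamma(x_K-y)$ and integrate in $y$. On the
right-hand side we would find $D_\sigma-X^1_\sigma$ if $\gamma$ were
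evaluated, in each term, at the same point as $\bw$. For $x\in[x_K,x_L]$,
\eqref{gradgamma} gives
$|\gamma(x-y)-\gamma(x_K-y)|\leq C(\theta\one_{S_2})(x-y)$. Changing
variables to $z=x-y$ in the error terms, we obtain
\begin{equation}\label{step2}
X^1_\sigma-D_\sigma\leq-\tau_\sigma(W_L-W_K)\int\rho(y)\gamma(x_K-y)
(\iota_L-\iota_K)(y)\,dy+C(m_\sigma+N_\sigma).
\end{equation}

{\it Step 3: the cell terms.} By \eqref{id2},
\[
\sum_\sigma X^2_\sigma-\sum_KD_K=-\sum_K\int_K\int\rho(y)\,
\one_{\{\bw(x-y)<W_K\}}\,\div(\gamma\nabla\bw)(x-y)\,dy\,dx.
\]
We replace the indicator by $\iota_K(y)$. This modifies the integrand only
if $x-y\in P(W_K,h)$. By \eqref{gradgamma} and Lemma \ref{lem:slab}, the
error for the cell $K$ is at most $C|K|m_K$. Green's formula now gives
\begin{equation}\label{step3}
\sum_\sigma X^2_\sigma-\sum_KD_K\leq\sum_\sigma\int\rho(y)(\iota_L-\iota_K)(y)
\int_\sigma(\gamma\partial_n\bw)(x-y)\,d\Ha(x)\,dy+Cm.
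\end{equation}

{\it Step 4: the flux error.} We apply \eqref{kato} in \eqref{step2} and
add \eqref{step3}:
\[
X-D\leq\sum_\sigma\int\rho(y)\,|\iota_L-\iota_K|(y)\,|e_\sigma(y)|\,dy+Cm,
\]
where
\[
e_\sigma(y)=\int_\sigma(\gamma\partial_n\bw)(x-y)\,d\Ha(x)
-|\sigma|\gamma(x_K-y)\frac{\bw(x_L-y)-\bw(x_K-y)}{d_\sigma}.
\]
By \eqref{orth}, the quotient is the mean of $\partial_n\bw(\cdot-y)$ over
$[x_K,x_L]$. Let $p_\sigma=x_K+r_{K,L}n$, a point of this segment. By
\eqref{gradgamma} and the bound $h|\nabla^2\bw|\leq C\Omega$, we have
$|e_\sigma(y)|\leq C|\sigma|(\Omega\one_{S_2})(p_\sigma-y)$. Suppose that
$z=p_\sigma-y$ belongs to $S_2$ and that $\iota_L(y)\neq\iota_K(y)$. Then
one of the following holds:
\begin{itemize}
\item $\bw(z)\in I_\sigma$;
\item $\one_{\{\bw<W_K\}}$ takes different values at $z$ and $x_K-y$, so
that $z\in P(W_K,r_{K,L})$;
\item $\one_{\{\bw<W_L\}}$ takes different values at $z$ and $x_L-y$, so
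that $z\in P(W_L,r_{L,K})$.
\end{itemize}
By Lemma \ref{lem:slab}, the term of index $\sigma$ is at most
$CN_\sigma+C|\sigma|(r_{K,L}m_K+r_{L,K}m_L)$. With \eqref{Nsigma} and
\eqref{green}, this proves \eqref{goal}. \qed
\vspace{5pt}

We arrive at the one-sided consistency inequality.

\begin{theorem}\label{th:diff}
There is a constant $C$, depending on $d$ only, such that for every
admissible mesh as in Section \ref{frame}, every $\eps\geq h$, every
$(W_K)\in L^1_\Tr$ and every $w$ as above,
\[
\Di\leq C\,\frac h\eps\,\|\nabla^2w\|.
\]
\end{theorem}
\noindent{\bf Proof.}
Fix $\Lambda$ as required above. By Lemmas \ref{lem:comp} and
\ref{lem:absorb}, $X[\bw,\gamma_2]\leq D[w,1]$. Lemmas \ref{lem:split} and
\ref{lem:cross} then give
\[
\Di\leq X[w,1]-X[\bw,1]+X[\bw,1-\gamma_2]
\leq\frac C{\eps^2}\|w-\bw\|+\frac C\eps\|(1-\gamma_2)\nabla\bw\|.
\]
We have $\|w-\bw\|\leq Ch^2\|\nabla^2w\|$ and
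$(1-\gamma_2)|\nabla\bw|\leq2\Lambda\Omega$. We conclude by \eqref{Omega}
and $h\leq\eps$. \qed

\section{Analysis in the General Setting}\label{general}

\subsection{Analysis of the Convective Term}\label{conv}

The purpose of the operator $\Lo$ in \eqref{eqv} is to supply a
dissipation that absorbs the convective error. For $s\in\R$, put
$\Phi_s=\rho*(s-v)_+$. An inspection of the four possible cases shows that
\begin{equation}\label{jump}
\begin{split}
-\one_{\{v(z)<s\}}\bigl(v(z')-v(z)\bigr)&=(s-v(z'))_+-(s-v(z))_+\\
&\quad-\bigl|\one_{\{v(z)<s\}}-\one_{\{v(z')<s\}}\bigr|\,|v(z')-s|.
\end{split}
\end{equation}
After integration against $\omega\rho(x-z)J(z-z')$, the first line on the
right-hand side gives $\Lo\Phi_s(x)$. Since $J$ is even and
$|\nabla^2\Phi_s|\leq C\eps^{-1}\rho*|\nabla v|$,
\begin{equation}\label{LPhi}
|\Lo\Phi_s(x)|\leq C\omega\ell^2\eps^{-1}(\rho*|\nabla v|)(x),\qquad s\in\R.
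\end{equation}

\begin{prop}\label{prop:conv}
The constants $\Lambda_1$ and $\Lambda_2$ can be chosen so that
\[
\Co\leq C\beta\Bigl(\frac{\lambda h}\eps+\kappa\eps\Bigr)\|\nabla v\|.
\]
\end{prop}
\noindent{\bf Proof.}
Until the last lines, the constants do not depend on $\Lambda_1$ and
$\Lambda_2$. We write $g_{K,L}$ for $g_{K,L}(u_K,u_L)$, and we put
$G_K=\rho*\chi_K$ and
\[
Q_K=\iint\rho(x_K-z)J(z-z')\,|\chi_K(z)-\chi_K(z')|\,|v(z)-v(z')|\,dz\,dz'.
\]

{\it Step 1: the artificial viscosity.} If $\chi_K(z)\neq\chi_K(z')$, then
$|v(z)-u_K|+|v(z')-u_K|=|v(z)-v(z')|$. We use \eqref{jump} and
\eqref{LPhi}, and we symmetrize in $(z,z')$:
\begin{equation}\label{c1}
-\sum_K\int_K\rho*(\chi_K\Lo v)\,dx\leq
C\frac{\omega\ell^2}\eps\|\nabla v\|-c\,\omega\sum_K|K|Q_K.
\end{equation}

{\it Step 2: the exact flux.} We have $\div F(z,v)=a(z,v)\cdot\nabla v$. In
\[
\sum_K\int_K\int\rho(x-z)\chi_K(z)\,a(z,v(z))\cdot\nabla v(z)\,dz\,dx,
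\]
we replace $a(z,\cdot)$ by $a(x,\cdot)$, at a cost of at most
$C\kappa\eps\|\nabla v\|$. As ${\rm div}_xF=0$, the inner integral becomes
the divergence in $x$ of
\[
\int\rho(x-z)\chi_K(z)\bigl(F(x,v(z))-F(x,u_K)\bigr)dz.
\]
We apply Green's formula in $K$. On each face, we then replace
$F(x,\cdot)\cdot n_{K,L}$ by $F_{K,L}$. The error is
$\int_\sigma\int\rho(x-z)\psi(x,v(z))\,dz\,d\Ha(x)$, where $\psi(x,s)$ has
zero mean over $x\in\sigma$ and is $C\kappa h_K$-Lipschitz continuous in
$s$. We may thus subtract $\rho(x_K-z)$ from $\rho(x-z)$, which bounds
this error by $C\kappa h_K^2|\sigma|(\rho*|\nabla v|)(x_K)$. The sum of
these errors is at most $C\beta\kappa h\|\nabla v\|$.

{\it Step 3: the numerical dissipation.} Since
$\sum_{L\sim K}|\sigma|F_{K,L}(u_K)=0$, we may replace $g_{K,L}$ by
$\delta_{K,L}=g_{K,L}-F_{K,L}(u_K)$ in the first sum of \eqref{defC}. We
also replace $|\sigma|G_K(x_K)$ by $\int_\sigma G_K\,d\Ha$. This leaves a
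remainder of at most
\[
\mathcal R=\sum_K\sum_{L\sim K}|\delta_{K,L}|\int_\sigma|G_K(x)-G_K(x_K)|\,d\Ha(x).
\]
Together with Step 2, the pair $(K,L)$ now contributes
$\int_\sigma\rho*\bigl(\chi_K(F_{K,L}(v)-g_{K,L})\bigr)d\Ha$. By the
monotonicity of the flux,
\[
(\chi_K-\chi_L)\bigl(F_{K,L}(v)-g_{K,L}\bigr)=-k_\sigma,\qquad
k_\sigma:=|\chi_K-\chi_L|\,|F_{K,L}(v)-g_{K,L}|.
\]
Hence the pairs $(K,L)$ and $(L,K)$ contribute together $-H_\sigma$, where
$H_\sigma=\int_\sigma\rho*k_\sigma\,d\Ha\geq0$.

{\it Step 4: the remainder.} We have
$\nabla G_K=\rho_0*\nabla\varphi*\chi_K$ and
\[
(\nabla\varphi*\chi_K)(\zeta)=\iint\nabla\varphi(\zeta-z)\varphi(\zeta-z')
\bigl(\chi_K(z)-\chi_K(z')\bigr)dz\,dz'.
\]
Therefore, for $x\in K$,
\begin{equation}\label{gradG}
|G_K(x)-G_K(x_K)|\leq C\frac{h_K}\ell\iint\rho(x_K-z)J(z-z')
|\chi_K(z)-\chi_K(z')|\,dz\,dz'.
\end{equation}
We claim that, if $\chi_K(z)\neq\chi_K(z')$, then
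\begin{equation}\label{claim}
|\delta_{K,L}|\leq\lambda|v(z)-v(z')|+k_\sigma(z)+k_\sigma(z').
\end{equation}
We may assume that $u_L\neq u_K$. One of the two numbers $v(z),v(z')$ is
smaller than $u_K$ and the other is not. Let $s$ be the former if
$u_L<u_K$, and the latter if $u_L>u_K$. Then $|s-u_K|\leq|v(z)-v(z')|$. If
$\one_{\{s<u_K\}}\neq\one_{\{s<u_L\}}$, we write
$|\delta_{K,L}|\leq|g_{K,L}-F_{K,L}(s)|+\lambda|s-u_K|$. Otherwise $u_L$
lies between $u_K$ and $s$, and
$|\delta_{K,L}|\leq\lambda|u_L-u_K|\leq\lambda|s-u_K|$. This proves
\eqref{claim}. From \eqref{gradG}, \eqref{claim} and the definition of
$\beta$,
\[
\mathcal R\leq C\frac h\ell\sum_\sigma H_\sigma
+C\frac{\beta\lambda}\ell\sum_K|K|Q_K.
\]
For $\Lambda_1$ large, the first term is absorbed by
$-\sum_\sigma H_\sigma$. For $\Lambda_2$ large, the second one is absorbed
by the last term of \eqref{c1}. Once these constants are fixed,
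$\omega\ell^2\leq C\beta\lambda h$. \qed
\vspace{5pt}

The artificial viscosity costs no more than the other errors.

\begin{lem}\label{lem:uv}
We have $\|u(T)-v(T)\|\leq CV(\eps+hR(T)/\eps)$.
\end{lem}
\noindent{\bf Proof.}
Let $\tilde E(t)=\E\int(u(t,x)-v(t,x-Y))_+dx$. For a fixed value of $Y$,
the diffusive terms give a nonpositive contribution to $\tilde E'$, by
Kato's inequality. The convective terms form a divergence once
$a(x-Y,\cdot)$ has been replaced by $a(x,\cdot)$, which costs
$C\kappa\eps V$ in expectation. The term $\Lo v$ contributes at most
$C\beta\lambda hV/\eps$, by \eqref{jump} and \eqref{LPhi} with $s=u(t,x)$.
Moreover, $\tilde E(t)$ differs from $\int(u-v)_+dx$ by at most $C\eps V$.
Finally $\|u-v\|=2\int(u-v)_+dx$, since $u$ and $v$ have the same
integral. \qed

\subsection{Analysis of the Numerical Scheme}

We can now state the error estimates. The data are no longer assumed to be
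smooth.

\begin{theorem}\label{th:semi}
Let the data, the mesh and the numerical flux be as in Section
\ref{frame}, with $u^0\in L^1\cap L^\infty\cap BV(\R^d)$. There is a
constant $C$, depending on $d$ only, such that the solution of the
semi-discrete scheme satisfies, for all $T\geq0$,
\[
\|u_h(T)-u(T)\|\leq Ce^{C\beta\kappa T}|u^0|_{BV}
\Bigl(h+(\beta\lambda hT)^{1/2}+h^{1/2}(MT)^{1/4}\Bigr).
\]
\end{theorem}
\noindent{\bf Proof.}
The cells being convex, the $L^1$ Poincar\'e inequality of \cite{AD} gives
$\|u_h^0-u^0\|\leq(h/2)|u^0|_{BV}$. This settles the case $T=0$.

Let $T>0$ and assume first that the data are smooth. Then
\[
E(0)\leq C\,\E\|u_h^0-u^0(\cdot-Y)\|\leq C\eps|u^0|_{BV}.
\]
By Proposition \ref{prop:E}, Theorem \ref{th:diff} and Proposition
\ref{prop:conv},
\[
E'\leq C\frac h\eps\bigl(\|\partial_tv\|+\|\nabla^2A(v)\|
+\beta\lambda\|\nabla v\|\bigr)+C\beta\kappa\eps\|\nabla v\|.
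\]
Proposition \ref{prop:reg} and the bound $\int_0^TR(t)t^{-1}dt\leq2R(T)$
yield $E(T)\leq CV(\eps+hR(T)/\eps)$. As $u_h$ and $v$ have the same
integral,
\[
\|u_h(T)-v(T)\|=2\int(u_h-v)_+(T,x)\,dx\leq CE(T)+C\eps V.
\]
We add the bound of Lemma \ref{lem:uv} and choose
$\eps=\ell+(hR(T))^{1/2}$. This gives
\begin{equation}\label{short}
\|u_h(T)-u(T)\|\leq CV\bigl(h+(hR(T))^{1/2}\bigr),
\end{equation}
which is the announced estimate.

For general data, we keep the mesh fixed and regularize at a scale
$\delta$. Let $F^\delta$ be the mollification of $F$ in $x$ and in $s$,
from which we subtract its value at $s=0$. Let $A^\delta(s)$ be $\delta s$
plus the mollification of $A$, normalized in the same way. Choose
$u^{0,\delta}\in\mathcal C_c^\infty$, uniformly bounded and converging to
$u^0$ in $L^1$, with $\limsup|u^{0,\delta}|_{BV}\leq|u^0|_{BV}$. Let
$\tilde g(s,s')$ be the average of $g_{K,L}(s-r,s'-r)$ against the
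mollifier in $r$. The function $b(s)=F^\delta_{K,L}(s)-\tilde g(s,s)$ is
$\kappa\delta$-Lipschitz continuous. Hence
\[
g^\delta_{K,L}(s,s')=\tilde g(s,s')
+\tfrac12\bigl(b(s)+b(s')+\kappa\delta(s-s')\bigr)
\]
is a monotone flux that satisfies \eqref{flux} for $F^\delta$. The smooth
case applies, with the constants $\lambda+\kappa\delta$, $M+\delta$ and
$\kappa$. The maps $B^\delta$ are uniformly Lipschitz continuous on
$L^1_\Tr$, and they converge pointwise to $B$ by dominated convergence. So
$u_h^\delta(T)\to u_h(T)$ in $L^1$. Since $u^\delta(T)\to u(T)$ in
$L^1_{\rm loc}$, Fatou's lemma gives \eqref{short}. \qed
\vspace{5pt}

The same limit in Proposition \ref{prop:reg} shows that the entropy
solution satisfies
\begin{equation}\label{modulus}
\|u(t')-u(t)\|\leq CV\int_t^{t'}\frac{R(r)}r\,dr,\qquad0\leq t\leq t'\leq T.
\end{equation}

\begin{theorem}\label{th:full}
Under the assumptions of Theorem \ref{th:semi}, let $n\geq1$,
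$T=n\Delta t$, and let $\mathcal E=CV(h+(hR(T))^{1/2})$.

{\rm(i)} Under Condition \eqref{CFL}, the explicit scheme satisfies
$\|u_h^n-u(T)\|\leq\mathcal E$.

{\rm(ii)} For any $\Delta t>0$, the implicit scheme satisfies
\begin{align}
\|u_h^n-u(T)\|&\leq\mathcal E+12\sup_{r\leq(T\Delta t)^{1/2}}\|u(r)-u^0\|,
\label{imp1}\\
\|u_h^n-u(T)\|&\leq\mathcal E+CV\Bigl(\beta\lambda(T\Delta t)^{1/2}
+\bigl(h+(M\Delta t)^{1/2}\bigr)\log(1+n)\Bigr).\label{imp2}
\end{align}
\end{theorem}
\noindent{\bf Proof.}
By Proposition \ref{prop:euler} of the Annex and by \eqref{short},
inequality \eqref{imp1} holds for both schemes. Condition \eqref{CFL}
implies $\beta\lambda\Delta t\leq h$. It also implies $M\Delta t\leq2h^2$,
because $\tau_\sigma\geq|\sigma|r_{K,L}/(2h^2)$ and by \eqref{green}. Thus
$R((T\Delta t)^{1/2})\leq C(hR(T))^{1/2}$, and (i) follows from
\eqref{modulus}.

To prove \eqref{imp2}, we split $[0,T]$ at the times $t_j=2^j\Delta t<T$,
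$j\geq0$. On each piece we apply Proposition \ref{prop:euler}, restarting
from the semi-discrete solution. The errors add up, since the implicit
scheme is a contraction. The first step contributes at most
$CV(h+R(\Delta t))$. The piece that starts at $t_j$ has at most $2^j$
steps. By \eqref{short} and \eqref{modulus}, it contributes at most
\[
CV\Bigl(h+(hR(t_j))^{1/2}+2^{-j/2}R(t_j)\Bigr).
\]
We have $2^{-j/2}R(t_j)=\beta\lambda(t_j\Delta t)^{1/2}+(M\Delta t)^{1/2}$
and $R(t_{j+1})\geq\sqrt2R(t_j)$. Summing over $j$ gives \eqref{imp2}.
\qed
\vspace{5pt}

Thus the error of the implicit scheme is $O(h^{1/2}+\Delta t^{1/2})$
whenever $u$ is Lipschitz continuous in time with values in $L^1$, which
is the setting of \cite{KRS1}. For an arbitrary $BV$ datum, we lose a
logarithm.

Taking $\lambda=\kappa=0$, we get an estimate in which the mesh appears
only through $h$.

\begin{cor}\label{cor:pure}
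For the equation $\partial_tu=\Delta A(u)$, the semi-discrete scheme and,
under \eqref{CFL}, the explicit scheme have an $L^1$ error at time $T$ of
at most
\[
C\,|u^0|_{BV}\bigl(h+h^{1/2}(MT)^{1/4}\bigr)
\]
on every admissible mesh as in Section \ref{frame}, where $C$ depends on
$d$ only.
\end{cor}

\noindent{\bf Remark.}
The exponent $1/2$ in Theorems \ref{th:semi} and \ref{th:full} cannot be
improved. If $A$ vanishes on the range of $u^0$ and $F$ is linear, the
problem reduces to transport, and the error of the upwind scheme for a
step function is of exact order $h^{1/2}$ on a uniform grid \cite{TT}. We
do not claim that this exponent is optimal in the subclass $F=0$, nor that
the dependence on $\beta$ is optimal.

\section{Annex}\label{annex}

\subsection{Regularity of the Auxiliary Solution}

We prove Proposition \ref{prop:reg}. The argument applies to $u$ as well,
by taking $\omega=0$. Here $a$ and $A'$ stand for $a(x,v)$ and $A'(v)$,
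and $w=A(v)$. Differentiating \eqref{eqv}, we find
\begin{equation}\label{lin}
\mathcal P(\partial_tv)=0,\qquad
\mathcal P(\partial_iv)=-(\partial_{x_i}a)(x,v)\cdot\nabla v,
\end{equation}
where $\mathcal Pq=\partial_tq+\div(aq)-\Delta(A'q)-\Lo q$.

{\it Step 1: total variation and its dissipation.} Let $p=\nabla v$. For
$\delta>0$, put
\[
j=(|p|^2+\delta^2)^{1/2}-\delta,\qquad e=(|p|^2+\delta^2)^{-1/2}p.
\]
We multiply the equation for $p_i$ by $e_i$, sum over $i$ and integrate in
$x$. The convective term gives $\int(e\cdot p-j)\,\div[a(x,v)]\,dx$. This
is $O(\delta)$, since $0\leq e\cdot p-j\leq\delta$ and
$\div[a(x,v)]=\partial_sa\cdot p$ is integrable. By convexity,
$\int e\cdot\Lo p\leq\int\Lo j=0$. The diffusive term is
\[
-\sum_k\int A'\,\partial_ke\cdot\partial_kp
-\sum_k\int A''(v)\,p_k\,\partial_ke\cdot p.
\]
The second sum is $O(\delta)$, because
$|p|\,|\partial_ke\cdot p|\leq\delta|\partial_kp|$. Where $p\neq0$, let
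$\Pi$ be the orthogonal projection onto $p^\perp$. Then
$\partial_ke\cdot\partial_kp\geq(|p|^2+\delta^2)^{-1/2}|\Pi\partial_kp|^2$,
and the left-hand side is nonnegative everywhere. We integrate in time,
let $\delta\to0$ and use Gronwall's lemma. For $t\leq T$, this gives
\begin{equation}\label{bern}
\|\nabla v(t)\|+\int_0^t\int_{\{\nabla v\neq0\}}
A'\frac{|\Pi\nabla^2v|^2}{|\nabla v|}\leq e^{C\kappa t}|u^0|_{BV}\leq V.
\end{equation}
In particular $\|a\cdot\nabla v\|+\|\Lo v\|\leq C\beta\lambda V$.

{\it Step 2: the time derivative.} For $r\in\R^d$, set
$\psi(t,x,r)=2t\,\partial_tv+r\cdot\nabla v$. Then
\[
{\rm div}_x\nabla_r(A'\psi)=\Delta w,\qquad\Delta_r(A'\psi)=0.
\]
By \eqref{lin} and \eqref{eqv},
\[
\partial_t\psi+{\rm div}_x(a\psi)
=\sum_i(\partial_{x_i}+\partial_{r_i})^2(A'\psi)+\Lo\psi+\mathcal S,
\]
where $\Lo$ acts on $x$ and
\[
\mathcal S=2\Lo v-2a\cdot\nabla v-\sum_ir_i(\partial_{x_i}a)(x,v)\cdot\nabla v.
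\]
Fix $t_0\in(0,T]$. Let $\mu(r)$ be the density $\rho_0$ with $\eps$
replaced by $(Mt_0)^{1/2}$, so that $M|\Delta\mu|\leq C\mu/t_0$. Put
$Z(t)=\iint|\psi|\mu(r)\,dr\,dx$. By Kato's inequality,
\[
Z'\leq\frac C{t_0}Z+CV\bigl(\beta\lambda+\kappa(Mt_0)^{1/2}\bigr),\qquad
Z(0)\leq C(Mt_0)^{1/2}V.
\]
Hence $Z(t_0)\leq CVR(t_0)$. Since $\mu$ is even,
$\int\psi\mu\,dr=2t\,\partial_tv$, so that
$2t_0\|\partial_tv(t_0)\|\leq Z(t_0)$. This is the second bound of the
proposition. By \eqref{eqv}, we also get $\|\Delta w(t)\|\leq CVR(t)/t$.

{\it Step 3: the Hessian.} We have $\Pi\nabla^2w=A'\,\Pi\nabla^2v$. By
\eqref{bern} and the Cauchy--Schwarz inequality,
\[
\int_0^T\int_{\{\nabla v\neq0\}}|\Pi\nabla^2w|
\leq V^{1/2}\Bigl(\int_0^T\int A'|\nabla v|\Bigr)^{1/2}\leq(MT)^{1/2}V.
\]
Take an orthonormal basis whose last vector is parallel to $\nabla v$. The
matrix $\nabla^2w$ is symmetric, so $\Pi\nabla^2w$ determines all its
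entries except the last diagonal one, which is recovered from the trace.
Thus $|\nabla^2w|\leq C|\Pi\nabla^2w|+|\Delta w|$ where $\nabla v\neq0$.
On the set $\{\nabla v=0\}=\{\nabla w=0\}$, the Hessian of $w$ vanishes
almost everywhere. The third bound now follows from Step 2. \qed

\subsection{Discretization in Time}

If $k>0$ satisfies \eqref{CFL} in place of $\Delta t$, the map $I+kB$
preserves the order and the integral. It is therefore a contraction of
$L^1_\Tr$ in the wide sense \cite{CT}. The implicit equation
$U-\Delta tB(U)=U^0$ can be rewritten as
\[
(k+\Delta t)U=kU^0+\Delta t\,(I+kB)(U).
\]
So it has a unique solution, which depends on $U^0$ in a contractive way.
The flow $\mathsf S(t)$ of $B$, being a limit of Euler schemes, is a
contraction too. The next statement combines classical estimates
\cite{CL,MO,Bre}. We include a short proof.

\begin{prop}\label{prop:euler}
Let $(U^n)$ be given by the implicit scheme, or by the explicit scheme
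under \eqref{CFL}, from any $U^0\in L^1_\Tr$. Then
\[
\|U^n-\mathsf S(n\Delta t)U^0\|\leq
12\sup_{0\leq r\leq\sqrt n\,\Delta t}\|\mathsf S(r)U^0-U^0\|.
\]
\end{prop}
\noindent{\bf Proof.}
Let $(Z^n)$ be a sequence generated by the scheme, let $Z(t)$ be a
trajectory of the flow, and put $e_n(t)=\|Z(t)-Z^n\|$. We first check
that, for $n\geq1$ and almost every $t$,
\begin{equation}\label{clock}
\Delta t\,e_n'\leq e_{n-1}-e_n.
\end{equation}
In the explicit case, this follows from
\[
\Delta t\,(Z-Z^n)'+(Z-Z^n)=(I+\Delta tB)(Z)-(I+\Delta tB)(Z^{n-1}).
\]
In the implicit case, for small $k$, the vector $Z+kB(Z)-Z^n$ is the half
sum of
\[
(I+2kB)(Z)-(I+2kB)(Z^n)\quad\text{and}\quad
\Bigl(1-\frac{2k}{\Delta t}\Bigr)(Z-Z^n)+\frac{2k}{\Delta t}(Z-Z^{n-1}).
\]
We take norms and let $k\to0$.

Suppose that $Z(0)=Z^0$. Then $e_0(t)\leq t\|B(Z^0)\|$ and
$e_n(0)\leq n\Delta t\|B(Z^0)\|$. Let $N_t$ be a Poisson variable with
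mean $t/\Delta t$. The functions $\Delta t\|B(Z^0)\|\,\E|n-N_t|$ take
these boundary values and satisfy \eqref{clock} with equality. By
induction on $n$, they dominate $e_n(t)$. Hence
\begin{equation}\label{sqrtn}
\|Z^n-\mathsf S(n\Delta t)Z^0\|\leq s\|B(Z^0)\|,\qquad s=\sqrt n\,\Delta t.
\end{equation}

We choose for $Z^0$ the solution of $Z^0-sB(Z^0)=U^0$. By \eqref{sqrtn}
and the contraction properties,
$\|U^n-\mathsf S(n\Delta t)U^0\|\leq3\|Z^0-U^0\|$. Let $m$ be the supremum
in the statement, and let $f(t)=\|\mathsf S(t)U^0-Z^0\|$. Inequality
\eqref{clock}, applied to one implicit step of length $s$, gives
$sf'\leq m-f$ on $[0,s]$. Thus $f(0)-m\leq f(s)\leq e^{-1}f(0)+m$, and
$\|Z^0-U^0\|=f(0)\leq4m$. \qed

\end{document}
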